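\documentclass[11pt,reqno]{amsart}
\usepackage[letterpaper,margin=1.05in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{microtype}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\setlist{leftmargin=2.1em,itemsep=0.25em,topsep=0.45em}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}
\DeclareMathOperator{\circum}{circ}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\cost}{cost}
\newcommand{\cT}{\mathcal T}
\newcommand{\cL}{\mathcal L}

\title{Linear circumference from tough families}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 05C38; Secondary 05C40, 05C83}
\keywords{Graph toughness, circumference, long cycles, graph minors}

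\begin{document}
\begin{abstract}
Call a family of disjoint connected subgraphs of a graph $t$-tough if, for
every $r\ge2$, at least $tr$ vertices must be deleted to leave $r$ of its
members intact in different components. We prove that there are absolute
constants $t_0,c>0$ such that a graph with a $t_0$-tough family of $k\ge3$
members has a cycle of length at least $ck$. Consequently, for any $t>0$, a
$t$-tough graph has linear circumference once its large components obey the
toughness inequality with constant $t_0$. It also follows that the function
$x^{1/8}$ in the linear circumference criterion of Ma and Zhao can be replaced
by a positive nondecreasing function if and only if that function is unbounded.
\end{abstract}
\maketitle

\section*{AI declaration statement}
The results and text of this paper were produced by Claude, an AI system made
by Anthropic. The proofs have not been refereed. Results and ideas taken from
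earlier work are credited where they are used.

\section{Introduction}

Graphs are finite and simple unless they are called multigraphs. We write
$\circum(G)$ for the length of a longest cycle of $G$, and $\omega(G)$ for its
number of components. A vertex set is \emph{connected} if it is nonempty and
induces a connected subgraph. Let $\cT$ be a family of pairwise disjoint
connected sets in $G$. For $S\subseteq V(G)$, let $\omega_\cT(G-S)$ count the
components of $G-S$ that contain an entire member of $\cT$. We call $\cT$
\emph{$t$-tough} if
\begin{equation}\label{eq:tough}
 |S|\ge t\,\omega_\cT(G-S)\qquad\text{for all $S$ with }\omega_\cT(G-S)\ge2.
\end{equation}
When $\cT$ consists of all single vertices, this is Chv\'atal's definition of
a $t$-tough graph~\cite{Chv}. In general it asks for much less, since it
ignores every component that contains no member. For example, a square grid has
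toughness about one, but a tiling of it by large enough squares is a $t$-tough
family for any prescribed $t$. Counting only large components goes back to
Veldman~\cite{Vel}, and a metric version was recently proposed by
Georgakopoulos~\cite{Geo}.

\bigskip

Chv\'atal conjectured that large toughness forces a Hamilton cycle, and much of
the subsequent work asks how long a cycle a bound on the number of components
guarantees; see the survey~\cite{BBS}. Segal and Verstraete~\cite{SV1} and
Shan~\cite{Shan} showed that $2$-connected $t$-tough graphs of order $n$ have
circumference $\Omega_t(\log n)$. This had been conjectured by Broersma, van
den Heuvel, Jung, and Veldman~\cite{BHJV}, and is the correct order for
$t\le1$. For larger toughness, Segal and Verstraete~\cite{SV2} obtained
$\Omega(n^{1/20})$ when $t=15$, and Christoph, Hunter, and Sudakov~\cite{CHS}
obtained $(1-o(1))n$ when $t/\log^3n\to\infty$. Ma and Zhao~\cite{MZ} gave
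larger components more weight. They considered the condition
\begin{equation}\label{eq:MZ}
 \sum_{j\ge2}h(|X_j|)\le K|S|\qquad\text{for all }S\subseteq V(G),
\end{equation}
where $X_1,X_2,\dots$ are the components of $G-S$ in nonincreasing order of
size. They proved that it forces linear circumference when $h(x)=x^{1/8}$, and
used this to find cycles of linear length in connected vertex-transitive
graphs.

In the last two results, the price of cutting off a component grows with the
order of the graph or of the component. We show that a constant price is
enough, and that it need only be charged for the members of one family:

\begin{theorem}\label{thm:main}
There are absolute constants $t_0,c>0$ such that every graph $G$ with a
$t_0$-tough family $\cT$ of at least three members satisfies
\[
 \circum(G)\ge c\,|\cT|.
\]
\end{theorem}

The members may have any sizes and need not cover $G$, and nothing else is
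assumed about $G$. In the corollaries, $t_0$ and $c$ are the constants of
Theorem~\ref{thm:main}. The first shows that, for every $t>0$, only cutsets
leaving many \emph{large} components can keep the circumference of a $t$-tough
graph below linear.

\begin{corollary}\label{cor:tough}
Let $0<t\le1$, let $\lambda$ be a positive integer, and let $G$ be a $t$-tough
graph of order $n\ge18\lambda/t$. Suppose that for each $S\subseteq V(G)$, at
most $\max\{1,|S|/t_0\}$ components of $G-S$ have $\lambda$ or more vertices.
Then $\circum(G)\ge ctn/(6\lambda)$.
\end{corollary}

The case $\lambda=1$ gives linear circumference for $t_0$-tough graphs. The
second corollary determines which functions can be used in~\eqref{eq:MZ}.

\begin{corollary}\label{cor:MZ}
Let $h$ be a positive nondecreasing function on the positive integers. If $h$
is unbounded, then for every $K>0$, all sufficiently large $n$-vertex graphs
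satisfying~\eqref{eq:MZ} have circumference $\Omega_{h,K}(n)$. If $h$ is
bounded, then for some $K$ there are $2$-connected graphs of every order
$n\ge3$ that satisfy~\eqref{eq:MZ} and have circumference $O(\log n)$.
\end{corollary}

For bounded degree, the hypothesis becomes one of connectivity alone.

\begin{corollary}\label{cor:degree}
Let $\lambda$ be a positive integer, and let $G$ be a connected graph with
maximum degree $\Delta$ and order $n\ge3(\Delta+1)\lambda$. If every edge cut
with at least $\lambda$ vertices on each side has at least $t_0\Delta$ edges,
then $\circum(G)\ge cn/((\Delta+1)\lambda)$.
\end{corollary}

This includes cubic graphs of sufficiently large cyclic edge-connectivity.
Bondy conjectured a linear bound for these graphs already at cyclic
edge-connectivity four (see~\cite{MM}), and Liu, Yu, and Zhang~\cite{LYZ}
proved $\Omega(n^{0.8})$ for all $3$-connected cubic graphs.

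\bigskip

Complete graphs show that Theorem~\ref{thm:main} has the right order.
Corollary~\ref{cor:tough} is sharp up to a factor $O(\log\lambda)$. Indeed, for
$t\le1/2$ and $\lambda\ge2$, join a clique of order $s$ completely to
$\lfloor s/t\rfloor$ disjoint balanced binary trees of order $\lambda-1$. For
large $s$ this graph satisfies the hypotheses, and its circumference is
$O(s\log\lambda)$. In Corollary~\ref{cor:degree} the size of the cuts must grow
linearly with $\Delta$, since Jackson and Parsons~\cite{JP} constructed
$\Delta$-regular $\Delta$-connected graphs of circumference $o(n)$.

Our proof uses well-quasi-ordering and gives no explicit value of $t_0$; the
examples in~\cite{BHJV} show that $t_0>1$. It also controls only the length of
the cycle, and not which members the cycle visits. A positive answer to the
following question would contain Chv\'atal's conjecture.

\begin{problem}
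Is there a constant $t$ such that, for every $t$-tough family with at least
three members, some cycle meets all the members?
\end{problem}

The proof of Theorem~\ref{thm:main} finds disjoint paths of large total length,
each ending at a grid-like subgraph inside which paths can be reconnected. We
regard these subgraphs as terminals, which a closed walk may visit repeatedly.
Section~\ref{sec:terminals} shows that toughness gives a closed walk through
all terminals that repeats no other vertex. Section~\ref{sec:network}
constructs a sparse subgraph, to be set aside in advance, that keeps the
terminals tough. Section~\ref{sec:minimal} passes to a topological minor in
which no sparse subgraph can destroy all grids. Section~\ref{sec:proof} builds
the cycle.

\section{Toughness and paths between terminals}\label{sec:terminals}

In this section, $J$ is a graph, $T$ is an independent set of at least two
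vertices called \emph{terminals}, and $W=V(J)\setminus T$. For $S\subseteq W$,
let $\omega_T(J-S)$ count the components of $J-S$ that meet $T$. A vertex set
$A$ \emph{splits} $T$ if both $A$ and its complement meet $T$, and $\partial A$
is the set of edges leaving $A$. For a real function $\kappa$, we abbreviate
$\sum_{v\in S}\kappa(v)$ to $\kappa(S)$. We consider functions
$\kappa\colon W\to[0,\infty)$ such that
\begin{equation}\label{eq:kappa}
 \omega_T(J-S)-1\le\kappa(S)\qquad\text{for all }S\subseteq W.
\end{equation}
The first lemma is proved by growing moats around the terminals, a standard
device in network design; compare~\cite{GW}.

\begin{lemma}\label{lem:moat}
If~\eqref{eq:kappa} holds, then there is a random connected subgraph $F$ of $J$
containing $T$ such that $\mathbb E\deg_F(v)\le4\kappa(v)$ for all $v\in W$.
\end{lemma}

\begin{proof}
Taking $S=\emptyset$ shows that $T$ lies in one component of $J$. By the
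minimax theorem and continuity, it suffices to find, for each
$y\colon W\to(0,\infty)$, a connected subgraph $F$ containing $T$ with
\begin{equation}\label{eq:dual}
 \sum_{v\in W}y(v)\deg_F(v)\le4\sum_{v\in W}y(v)\kappa(v).
\end{equation}
The weight of a path is the sum of $y$ over its vertices in $W$. For $v\in W$,
let $d(v)$ be the least weight of a path from $T$ to $v$, not counting $v$
itself. For $r>0$, put
\[
 S_r=\{v\in W:d(v)<r\le d(v)+y(v)\},
\]
and let $A_r$ be the graph on $T$ in which two terminals are adjacent if a path
of weight less than $2r$ joins them.

Consider a path in $J-S_r$ between two terminals. Each of its vertices is
joined to some terminal by a path of weight less than $r$. Indeed, if this
holds for the predecessor of a vertex $v\in W$, then $d(v)<r$, and
$v\notin S_r$ gives $d(v)+y(v)<r$. The terminals so obtained for consecutive
vertices are equal or adjacent in $A_r$. Hence
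$\omega(A_r)\le\omega_T(J-S_r)\le1+\kappa(S_r)$.

Weight each pair of terminals by the least weight of a path between them. By
Kruskal's algorithm, a minimum spanning tree on $T$ has exactly
$\omega(A_r)-1$ edges of weight at least $2r$. Its total weight is therefore
\[
 2\int_0^\infty(\omega(A_r)-1)\,dr\le2\int_0^\infty\kappa(S_r)\,dr
 \le2\sum_{v\in W}y(v)\kappa(v).
\]
Let $F$ be the union of the paths corresponding to its edges. Each path adds at
most two to the degree of each of its vertices, so~\eqref{eq:dual} follows.
\end{proof}

We round this fractional solution by the method of Jain~\cite{Jain}, dropping
degree constraints as in Lau, Naor, Salavatipour, and Singh~\cite{LNSS}. Since
the fractional degrees are small, we can obtain degrees at most three.

\begin{lemma}\label{lem:round}
Let $k$ be a positive integer and $w\colon W\to[0,\infty)$. Suppose
that~\eqref{eq:kappa} holds and $\kappa(v)\le1/(36k)$ for all $v\in W$. Then
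there is $I\subseteq E(J)$ such that $|I\cap\partial A|\ge k$ whenever $A$
splits $T$, each vertex of $W$ meets at most three edges of $I$, and
\[
 \sum_{v\in W}w(v)\deg_I(v)\le36k\sum_{v\in W}w(v)\kappa(v).
\]
\end{lemma}

\begin{proof}
Give an edge $e$ the cost $w(e\cap W)$, and extend costs linearly to sets and
vectors. We maintain disjoint sets $I,E'\subseteq E(J)$ and a set
$W'\subseteq W$. Write $\partial'A=E'\cap\partial A$, and let $P$ be the
polytope of vectors $x\in[0,1]^{E'}$ with
\[
 x(\partial'A)\ge k-|I\cap\partial A|\quad(A\text{ splits }T),\qquad
 x(\partial'\{v\})\le1/9\quad(v\in W').
\]
We require that no edge of $I$ meets $W'$, that each vertex of $W\setminus W'$
meets at most three edges of $I\cup E'$, and that some $x\in P$ satisfies
\[
 \cost(I)+9\cost(x)\le36k\sum_{v\in W}w(v)\kappa(v).
\]
Initially $I=\emptyset$, $E'=E(J)$ and $W'=W$, and we may take
$x_e=k\,\mathbb P(e\in E(F))$, with $F$ from Lemma~\ref{lem:moat}. Once $E'$ is
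empty, $I$ is the desired set.

While $E'\ne\emptyset$, let $x$ be a vertex of $P$ of least cost. If some $x_e$
is zero, delete $e$ from $E'$. If some $x_e$ exceeds $1/9$, then $e$ does not
meet $W'$, and we move $e$ from $E'$ to $I$. If some $v\in W'$ meets at most
three edges of $E'$, delete $v$ from $W'$. Each operation preserves the
requirements, so it remains to show that one of them applies.

Suppose not. The function equal to $k-|I\cap\partial A|$ when $A$ splits $T$,
and to $-|I\cap\partial A|$ otherwise, is weakly supermodular. Jain's
uncrossing lemma~\cite[Section~4]{Jain} therefore gives a laminar family $\cL$
of sets with tight cut constraints, such that the incidence vectors of the sets
$\partial'A$, $A\in\cL$, form a basis for the span of all tight cut
constraints. Since $x$ is a vertex and $0<x_e\le1/9$ for all $e\in E'$,
\begin{equation}\label{eq:rank}
 |E'|\le|\cL|+|W'|.
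\end{equation}

Give $\deg_{E'}(v)-2$ tokens to each $v\in W'$, and $\deg_{E'}(v)$ tokens to
every other vertex. By~\eqref{eq:rank}, there are at most $2|\cL|$ tokens.
Vertices of $W'$ have degree at least four in $E'$, so each of them has at
least two tokens, and every vertex $v$ has at least $\deg_{E'}(v)/2$. In
particular, $\cL\ne\emptyset$.

View $\cL$ as a forest under inclusion. For $A\in\cL$, the number
$x(\partial'A)$ is a positive integer, so $|\partial'A|\ge9$. Thus each leaf of
$\cL$ contains more than four tokens. Suppose $A$ has exactly one child $B$.
Then $\partial'(A\setminus B)$ is the symmetric difference of $\partial'A$ and
$\partial'B$. It is nonempty by linear independence, and it is not a single
edge because $x(\partial'A)-x(\partial'B)$ is an integer. Hence $A\setminus B$
contains at least two tokens, whether or not it meets $W'$. The sets whose
tokens we have counted are disjoint, and $\cL$ has more leaves than members
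with two or more children. So there are more than $2|\cL|$ tokens, a
contradiction.
\end{proof}

A \emph{$T$-path} is a path with distinct ends in $T$ and all internal vertices
in $W$. A family of $T$-paths \emph{represents} the multigraph on $T$ that has
one edge joining the ends of each path. We use the following theorem of DeVos,
McDonald, and Pivotto~\cite[Theorem~1.6]{DMP} on packing $T$-connectors, which
improves a theorem of West and Wu~\cite{WW}.

\begin{theorem}[DeVos, McDonald, and Pivotto]\label{thm:DMP}
If $|\partial A|\ge6r+6$ whenever $A$ splits $T$, then there are $r$ families
of $T$-paths, with all paths pairwise edge-disjoint, each of which represents a
connected multigraph on $T$.
\end{theorem}

\begin{corollary}\label{cor:euler}
If $\omega_T(J-S)-1\le|S|/648$ for all $S\subseteq W$, then some family of
internally vertex-disjoint $T$-paths represents a connected multigraph on $T$
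with all degrees even.
\end{corollary}

\begin{proof}
Apply Lemma~\ref{lem:round} with $k=18$, and then Theorem~\ref{thm:DMP} with
$r=2$ to the graph $(V(J),I)$. The resulting paths are internally
vertex-disjoint, because vertices of $W$ have degree at most three. The second
multigraph is connected, so it has a subgraph with the same vertices of odd
degree as the first. Add this subgraph to the first multigraph.
\end{proof}

\section{Sparse subgraphs that retain toughness}\label{sec:network}

We need two facts about trees. The first is folklore.

\begin{lemma}\label{lem:partition}
Let $G$ be connected with maximum degree at most $\Delta\ge1$, and suppose that
at least $b$ of its vertices are marked, where $b$ is a positive integer. Then
$V(G)$ can be partitioned into connected sets, each with between $b$ and
$(\Delta+1)b$ marked vertices.
\end{lemma}

\begin{proof}
Root a spanning tree, and repeatedly cut off a minimal descendant subtree with
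at least $b$ marked vertices. Such a subtree has at most $\Delta(b-1)+1$ marked
vertices. When fewer than $b$ marked vertices remain, add what is left to the
last subtree removed.
\end{proof}

The second follows from the work of F\"urer and Raghavachari~\cite{FR}; it is
stated in this form by Long, Pettie, and Saranurak~\cite[Theorem~A.2]{LPS}.

\begin{theorem}\label{thm:FR}
Let $R\subseteq V(G)$ and $t>0$. If, for every $S\subseteq V(G)$, at most
$\max\{1,|S|/t\}$ components of $G-S$ meet $R$, then some tree in $G$ contains
$R$ and has maximum degree at most $2/t+3$.
\end{theorem}

It is convenient to replace a tough family by a set of vertices. Call
$R\subseteq V(G)$ \emph{$t$-robust} if, for all $S\subseteq V(G)$,
\begin{equation}\label{eq:robust}
 \phi_G(S):=\sum_X\min\{|X\cap R|,t\}\le2|S|+t,
\end{equation}
where the sum is over the components $X$ of $G-S$. We shall often use that
$x\mapsto\min\{x,t\}$ is subadditive, so that merging components cannot
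increase the sum.

\begin{lemma}\label{lem:roots}
A set $R$ consisting of one vertex from each member of a $t$-tough family is
$t$-robust.
\end{lemma}

\begin{proof}
The components containing a member contribute at most $\max\{t,|S|\}$
to~\eqref{eq:robust}. A vertex of $R$ in any other component belongs to a
member that meets $S$, and there are at most $|S|$ such members.
\end{proof}

Lemma~\ref{lem:round} gives no protection against the deletion of terminals. We
get around this by applying it to several disjoint sets of terminals, most of
which are only lightly damaged by any one cutset. The idea of using many
terminal sets comes from Chuzhoy and Khanna~\cite{CK}.

\begin{lemma}\label{lem:network}
Let $m$ be a positive integer, let $t\ge108m$, let $R$ be $t$-robust in $G$,
and let $w\colon V(G)\to[0,\infty)$. Suppose we are given disjoint trees in
$G$, called cells, each containing at least $t$ vertices of $R$ and each having
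one of the colors $1,\dots,m$. Then $G$ has a subgraph $N$ of maximum degree at
most $3m$ such that
\begin{equation}\label{eq:weight}
 w(V(N))\le\frac{108m^2}{t}\,w(V(G))
\end{equation}
and the union $N^*$ of $N$ and the cells has the following property. If
$S\subseteq V(G)$ meets $s_i$ cells of color $i$, and $r\ge2$ components of
$N^*-S$ contain an entire cell of color $i$, then
\begin{equation}\label{eq:color}
 r\le3|S|/m+108s_i.
\end{equation}
\end{lemma}

\begin{proof}
Fix a color $i$ with at least two cells; the other colors need no attention.
Form $J$ from $G$ as follows. For each cell of color $i$, add a terminal and
$36m$ further vertices, called its \emph{gates}. Join each gate to this
terminal and to all vertices of the cell. Let $\kappa$ equal $1/(36m)$ on the
gates and $3/t$ on $V(G)$.

To check~\eqref{eq:kappa}, let $S=S_0\cup S_1$, where $S_0\subseteq V(G)$ and
$S_1$ is a set of gates. At most $\kappa(S_1)$ terminals have all their gates
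in $S_1$. Suppose the other terminals occupy $a$ components of $J-S$, and
choose one of them in each. If a chosen terminal belongs to the cell $Q$, then
its component contains $V(Q)\setminus S_0$. The components of $G-S_0$ inside it
therefore contribute at least $t-|V(Q)\cap S_0|$ to $\phi_G(S_0)$. Thus
$at-|S_0|\le2|S_0|+t$, that is, $a-1\le\kappa(S_0)$. This
proves~\eqref{eq:kappa}.

Apply Lemma~\ref{lem:round} with $k=m$, giving the gates weight zero, to obtain
$I$. The edges of $I\cap E(G)$ and their ends form a graph $N_i$ of maximum
degree at most three, with $w(V(N_i))\le(108m/t)\,w(V(G))$. Let $N$ be the
union of the graphs $N_i$. The degree bound and~\eqref{eq:weight} follow.

Now let $X$ be one of the $r$ components in the statement. Add to $X$ the
terminals and gates of the cells of color $i$ that it contains. The resulting
set splits the terminals, so at least $m$ edges of $I$ leave it. A cell that
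meets $X$ and avoids $S$ lies in $X$. Hence each of these edges joins $X$
either to $S$ or to a gate of a cell that meets $S$. Summing over $X$ gives
$mr\le3|S|+3\cdot36ms_i$, which is~\eqref{eq:color}.
\end{proof}

Our first use of this lemma is a reduction to bounded degree.

\begin{lemma}\label{lem:degree}
For every positive integer $\tau$ there are $t$ and $D$ with the following
property. If $G$ has a $t$-tough family $\cT$ with $|\cT|\ge D$, then some
subgraph $G_0$ of $G$ with maximum degree at most $D$ has a $\tau$-robust set
of size at least $|\cT|/D$.
\end{lemma}

\begin{proof}
Put $m=111\tau$, $t=108m$ and $D=64mt$. Let $R$ consist of one vertex from each
member of $\cT$, so that $R$ is $t$-robust. It lies in one component of $G$,
and for $S\ne\emptyset$ at most $|S|+\max\{1,|S|/t\}\le2|S|$ components of
$G-S$ meet it. By Theorem~\ref{thm:FR}, $R$ lies in a tree $F$ of maximum
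degree at most seven.

Use Lemma~\ref{lem:partition} to divide $F$ into subtrees, called
\emph{groups}, each with between $8mt$ and $64mt$ vertices of $R$. Divide each
group in turn into subtrees with between $t$ and $8t$ vertices of $R$, and take
$m$ of these as cells, one of each color. Let $N$ be given by
Lemma~\ref{lem:network}, and put $G_0=F\cup N$. Its maximum degree is at most
$3m+7\le D$.

Suppose $r\ge2$ components of $G_0-S$ contain an entire group. Choose a color
$i$ with $s_i\le|S|/m$. At least $r$ components of $N^*-S$ contain a cell of
this color, so~\eqref{eq:color} gives $r\le111|S|/m=|S|/\tau$. The groups thus
form a $\tau$-tough family in $G_0$. There are at least $|\cT|/D$ of them, and
Lemma~\ref{lem:roots} applies.
\end{proof}

\section{A minimal topological minor}\label{sec:minimal}

For a vertex set $Y$ in a graph $H$, let $N_H(Y)$ be the set of vertices
outside $Y$ with a neighbor in $Y$. Suppose that $R$ is $\tau$-robust in $G_0$
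and $|R|>\tau$. Consider the graphs obtainable from $G_0$ by deleting edges,
deleting vertices outside $R$, and suppressing vertices of degree two outside
$R$, discarding any parallel edge that arises. Among those in which $R$ is
$\tau$-robust, choose $H$ with $|V(H)|+|E(H)|$ least. We call $H$ a
\emph{reduction} of $G_0$. Its circumference and maximum degree are at most
those of $G_0$.

Taking $S=\emptyset$ in~\eqref{eq:robust} shows that $R$ lies in one component,
so $H$ is connected. Outside $R$, deleting a vertex of degree one or
suppressing a vertex of degree two preserves~\eqref{eq:robust}. Hence every
vertex of $V(H)\setminus R$ has degree at least three.

We use the labeled form of the graph minor theorem~\cite{RS23}. A
vertex-labeled graph $L_0$ is a \emph{labeled minor} of $L$ if there are
disjoint connected sets $Y_x\subseteq V(L)$, for $x\in V(L_0)$, such that $Y_x$
contains a vertex $y_x$ with the same label as $x$, and an edge joins $Y_x$ to
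$Y_{x'}$ whenever $xx'\in E(L_0)$.

\begin{theorem}[Robertson and Seymour]\label{thm:wqo}
Every class of graphs with vertices labeled from a fixed finite set has a
finite subclass that contains a labeled minor of each graph in the class.
\end{theorem}

The next lemma is a form of protrusion replacement; compare~\cite{BFL}. It is
essential that $g$ depends neither on $\tau$ nor on the maximum degree.

\begin{lemma}\label{lem:protrusion}
There is a nondecreasing function $g$ with positive integer values such that,
in every reduction $H$, each $Y\subseteq V(H)\setminus R$ satisfies
$|Y|\le g(|N_H(Y)|)$.
\end{lemma}

\begin{proof}
Fix a set $B$ of size $b$. If the vertices of a graph $L$ are labeled by
subsets of $B$, form $L^+$ by adding $B$ as an independent set and joining each
vertex of $L$ to the elements of its label. Consider triples $(Z,\Pi,j)$, where
$Z\subseteq B$, $\Pi$ is a partition of $B\setminus Z$, and
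$j\in\{0,\dots,2b\}$. The \emph{type} of $L$ is the set of those triples for
which some $S\subseteq V(L)$ with $|S|\le j$ leaves no path in $L^+-Z-S$
between different classes of $\Pi$. There are finitely many types. Applying
Theorem~\ref{thm:wqo} to each, we obtain $a=a(b)$ such that every $L$ has a
labeled minor of the same type with at most $a$ vertices.

Now let $B=N_H(Y)$, and let $L=H[Y]$, with each vertex labeled by its set of
neighbors in $B$. Take such a labeled minor $L_0$, with sets $Y_x$ and vertices
$y_x$. Keep the edges from each $y_x$ to $B$, and one edge from $Y_x$ to
$Y_{x'}$ for each $xx'\in E(L_0)$. In each $Y_x$, keep a minimal tree
containing $y_x$ and the ends in $Y_x$ of the kept edges. Delete all other
vertices of $Y$ and all other edges meeting $Y$, and call the resulting
subgraph $H'$. Each tree was chosen to join at most $a$ vertices, so at most
$2a^2$ vertices of $Y$ have degree three or more in $H'$. We show that $R$ is
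$\tau$-robust in $H'$. Then $H'=H$ by minimality, so $|Y|\le2a^2$, and the
lemma follows.

Let $S\subseteq V(H')$. First suppose $|S\cap Y|>2b$, and put
$S^*=(S\setminus Y)\cup B$. Two vertices of $R$ that are joined by a path in
$H-S^*$ are also joined in $H'-S$, and $S^*\setminus S$ contains at most $b$
vertices of $R$. Hence
\[
 \phi_{H'}(S)\le\phi_H(S^*)+b\le2(|S|-b)+\tau+b\le2|S|+\tau.
\]

Now suppose $|S\cap Y|\le2b$, and put $Z=S\cap B$. Let $\Pi$ be the partition
of $B\setminus Z$ in which two vertices share a class if they are joined in
$H'-S$ using only edges that meet $Y$. Put $S_0=\{x:Y_x\cap S\ne\emptyset\}$.
A path in $L_0^+-Z-S_0$ between two vertices of $B$ yields such a connection,
so $(Z,\Pi,|S\cap Y|)$ belongs to the type of $L_0$. It therefore belongs to
the type of $L$. Let $S_1\subseteq Y$ witness this, and put
$S^*=(S\setminus Y)\cup S_1$.

A path in $H-S^*$ between vertices of $R$ consists of edges that avoid $Y$, and
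of subpaths through $Y$ whose ends share a class of $\Pi$. Its ends are thus
joined in $H'-S$. Since $R\cap S^*=R\cap S$ and $|S^*|\le|S|$, we obtain
$\phi_{H'}(S)\le\phi_H(S^*)\le2|S|+\tau$.
\end{proof}

Put $f(b)=2b+g(3b)$. Say that a graph is \emph{$b$-unbreakable} if
$\min\{|Y|,|Y'|\}\le f(b)$ for every partition $(Y,S,Y')$ of its vertex set
with $|S|\le b$ and no edge between $Y$ and $Y'$.

\begin{lemma}\label{lem:reduce}
For every positive integer $\tau$ there are integers $t_0$ and $C$ with the
following property. If $G$ has a $t_0$-tough family $\cT$ with $|\cT|\ge C$,
then there is a connected graph $H$ with at least $|\cT|/C$ vertices and
maximum degree at most $C$ such that
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\circum(H)\le\circum(G)$;
\item $H$ is $b$-unbreakable for every $b<\tau/2$;
\item every family of disjoint connected sets in $H$, each of size at least
$C$, is $(\tau/6)$-tough.
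\end{enumerate}
\end{lemma}

\begin{proof}
Take $t_0=t$, $D$, $G_0$ and a $\tau$-robust set $R$ from
Lemma~\ref{lem:degree}, and put $C=3\tau D+g(\tau D+\tau)$. Then
$|R|\ge3\tau$. Let $H$ be a reduction of $G_0$. Only (ii) and (iii) need proof.
Applying Lemma~\ref{lem:protrusion} to $Y\setminus R$ gives, for every
$Y\subseteq V(H)$,
\begin{equation}\label{eq:size}
 |Y|\le|Y\cap R|+g\bigl(|N_H(Y)|+|Y\cap R|\bigr).
\end{equation}

Let $(Y,S,Y')$ be a partition as above with $|S|\le b<\tau/2$. We may assume
$|Y'\cap R|\ge\tau$. Then~\eqref{eq:robust} gives
$\min\{|Y\cap R|,\tau\}\le2b<\tau$, so $|Y|\le f(b)$ by~\eqref{eq:size}.

Finally, suppose that $r\ge2$ components of $H-S$ have at least $C$ vertices.
By~\eqref{eq:size}, each contains at least $\tau$ vertices of $R$ or has at
least $\tau D$ neighbors in $S$. By~\eqref{eq:robust}, at most $1+2|S|/\tau$
are of the first kind. As $H$ has maximum degree at most $D$, at most
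$|S|/\tau$ are of the second kind. Hence $r\le2(r-1)\le6|S|/\tau$.
\end{proof}

The \emph{volume} $\vol(X)$ of $X\subseteq V(H)$ is the sum of the degrees in
$H$ of its vertices. In an unbreakable graph, deleting a set of small volume
leaves large treewidth.

\begin{lemma}\label{lem:width}
Let $k$ be a positive integer, and put $b=2k+3$, $a=(f(b)+b)^2$ and
$\delta=1/(16a)$. If $H$ is $b$-unbreakable with at least $5a$ edges, and
$\vol(X)\le\delta\vol(V(H))$, then $H-X$ has treewidth greater than $k$.
\end{lemma}

\begin{proof}
Suppose $H-X$ has a tree-decomposition of width at most $k$. By duplicating
bags, we may assume that the tree has maximum degree at most three, and that
the edges of $H-X$ are assigned to distinct nodes whose bags contain them.
Lemma~\ref{lem:partition} divides the tree into $p$ subtrees, carrying edge
sets $E_1,\dots,E_p$ of sizes between $a$ and $4a$. At least half of the edges
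of $H$ avoid $X$, so $p\ge|E(H)|/(8a)\ge\vol(X)$.

Let $S_j$ be the set of vertices that meet both $E_j$ and $E(H)\setminus E_j$.
A vertex of $S_j$ either lies in both bags of an edge of the tree leaving the
$j$th subtree, or occurs only in this subtree and has a neighbor in $X$. Thus
\[
 \sum_j|S_j|\le2(k+1)(p-1)+\vol(X)\le bp,
\]
and $|S_j|\le b$ for some $j$. Let $Y$ consist of the vertices outside $S_j$
that meet $E_j$, and put $Y'=V(H)\setminus(Y\cup S_j)$. No edge joins $Y$ to
$Y'$. Each of $Y\cup S_j$ and $Y'\cup S_j$ spans at least $a$ edges, so
$|Y|,|Y'|>f(b)$, a contradiction.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

We first describe the subgraphs that will act as terminals. A
\emph{$k$-switch} is a $2$-connected plane graph of maximum degree at most
three with distinguished vertices $p_1,\dots,p_k$ of degree two, called
\emph{ports}, in this order on its outer cycle, such that any disjoint pairs of
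ports that do not cross in this order can be joined by disjoint paths.

A $k$-switch exists for each $k\ge2$. In the $k\times k$ grid, join the top
vertices of columns $i<j$ by going down $j-i$ steps, across, and up again.
Disjoint noncrossing pairs then receive disjoint paths. Attach a pendant edge
in the outer face at each top vertex, and replace each vertex of degree at
least three by a cycle with one vertex for each incident edge. Remove the
pendant edges and their leaves, and take their other ends as the ports.

Fix $m=10^5$ and $q=f(m)+m$. A \emph{block} consists of an $(m+2)$-switch and
its mirror image, called its \emph{halves}, together with the two edges joining
$p_1$ and $p_2$ to their images. The other $m$ ports of each half are
\emph{free}, and all free ports lie on the outer face. Let $\Gamma$ be a planar
graph formed from $q$ blocks and one $2mq$-switch, called the \emph{trunk}, by
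adding a perfect matching between the free ports of the blocks and the ports of
the trunk. It has maximum degree three. By the excluded grid
theorem~\cite{RS5}, there is $k_0$ such that every graph of treewidth greater
than $k_0$ has a $\Gamma$ minor, and hence contains a subdivision of $\Gamma$.
We use the same names for the parts of such a subdivision.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $b$ and $\delta$ be given by Lemma~\ref{lem:width} for $k=k_0$. Choose an
integer $t\ge\max\{b,432m^2/\delta\}$, and let $t_0$ and $C$ be given by
Lemma~\ref{lem:reduce} for $\tau=6t$. All these constants are absolute.

The graph $G$ contains a cycle. Otherwise the members of $\cT$ would lie in one
tree, two of them would be nonadjacent, and a single vertex would separate
these two. By decreasing $c$, we may therefore assume that $|\cT|$ exceeds any
given absolute constant. Let $H$ be given by Lemma~\ref{lem:reduce}, and write
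$V=V(H)$ and $n=|V|$. Then $H$ is both $m$-unbreakable and $b$-unbreakable, and
it suffices to prove $\circum(H)=\Omega(n)$ for large $n$.

\bigskip

\emph{Setting aside a sparse subgraph.}
Partition $V$ into connected sets of sizes between $C$ and $C(C+1)$. They form
a $t$-tough family, so a set $R$ with one vertex from each is $t$-robust.
Contracting these sets leaves a connected graph of bounded degree. By
Lemma~\ref{lem:partition}, they can be merged into connected sets of bounded
size with at least $t$ vertices of $R$ each. Repeating this step, we partition
$V$ into connected \emph{groups}, each a union of at least $4m/\delta$ of the
merged sets and each of size at most an absolute constant $M$.

In each group, take spanning trees of the $m$ merged sets of least volume as
cells, one of each color $1,\dots,m$. The cells have total volume at most
$(\delta/4)\vol(V)$. Apply Lemma~\ref{lem:network} with $w(v)=\deg_H(v)$.
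By~\eqref{eq:weight} and the choice of $t$,
\begin{equation}\label{eq:small}
 \vol(V(N^*))\le(\delta/2)\vol(V).
\end{equation}

\bigskip

\emph{Finding blocks.}
A \emph{unit} consists of a subdivided block $B$ in $H-V(N^*)$, a choice of one
half of $B$, called its \emph{switch}, and the following paths. Here $e_0$ is
the number of edges in an unsubdivided block.
\begin{enumerate}[label=(\alph*)]
\item The \emph{loop} is a path in $B$ of length at least $|V(B)|/e_0$. It
joins the two ports of the switch that are not free, and is otherwise disjoint
from the switch.
\item For $1\le i\le m$, the \emph{$i$th leg} starts at the $i$th free port of
the switch, is otherwise disjoint from $B$, and ends in a cell of color $i$.
\end{enumerate}
We require that no vertex lies on more than three legs, and that the unit meets
at most $|V(B)|+m^2$ groups. The legs are allowed to cross $N^*$.

Let $U$ be a union of groups, and let $U'$ be the set of vertices within
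distance $mM$ of $U$. We claim that
\begin{equation}\label{eq:claim}
 \text{if }\vol(U')\le(\delta/2)\vol(V),\text{ then $H-U$ contains a unit.}
\end{equation}
By~\eqref{eq:small} and Lemma~\ref{lem:width}, the graph $H-U'-V(N^*)$ contains
a subdivision of $\Gamma$. Let $B_1,\dots,B_q$ be its blocks, and choose
$a_j\in V(B_j)$ for each $j$.

We first find $m$ disjoint paths in $H-U$ from $A=\{a_1,\dots,a_q\}$ to cells
of different colors. For each color $i$, add to $H-U$ a vertex $u_i$ adjacent
to all its vertices in cells of color $i$. If the paths do not exist, then by
Menger's theorem a set $Z$ of fewer than $m$ vertices meets all paths from $A$
to $\{u_1,\dots,u_m\}$. Choose $u_i\notin Z$, and let $Y$ be the union of the
components of $H-U-Z$ that meet $A$. Then $|Y|>q-m=f(m)$, and $Y$ meets no cell
of color $i$. Every group is connected and contains such a cell, so every group
that meets $Y$ also meets $Z$. Thus $|Y|<mM$. Since $A$ avoids $U'$, no vertex
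of $Y$ has a neighbor in $U$, and hence $N_H(Y)\subseteq Z$. For large $n$,
this contradicts the $m$-unbreakability of $H$.

Choose these paths $P_1,\dots,P_m$, with $P_i$ ending in color $i$, so as to
use as few edges outside $B_1\cup\dots\cup B_q$ as possible. Suppose they meet
a block $B_j$ although none of them starts at $a_j$. Follow a path in $B_j$
from $a_j$ until it first meets some $P_i$, and use it in place of the initial
part of $P_i$. That part began in another block, so an edge outside the blocks
is saved, a contradiction. Thus the paths meet only the $m$ blocks in which
they start. Let $B$ be any other block.

A longest subdivided edge of $B$ has length at least $|V(B)|/e_0$. Take as the
switch a half of $B$ that does not contain it. The other half is $2$-connected,
so any two of its vertices are joined in it by a path through any prescribed
edge. Hence there is a loop containing this longest subdivided edge.

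The $m$ free ports of the switch are matched to $m$ ports of the trunk. Select
$m$ more ports of the trunk, one matched to each block in which a path $P_i$
starts. Any two disjoint sets of $m$ points on a circle have a noncrossing
perfect matching between them, obtained by repeatedly pairing consecutive
points from different sets. So the subdivision of $\Gamma$ contains $m$
disjoint paths from the free ports of the switch to the first vertices of
$P_1,\dots,P_m$, meeting $B$ only at those ports. Concatenate them with the
paths $P_i$, shorten the resulting walks to paths, and number the free ports
accordingly. This gives legs, with no vertex on more than two of them.

It remains to limit the number of groups met. Call a group \emph{clean} if it
avoids $B$, and treat the legs in turn. If the $i$th leg meets at least $m$
clean groups, choose one of the first $m$ that was not chosen for an earlier
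leg. Stop the leg when it first enters this group, and continue it inside the
group to the cell of color $i$. Afterwards each leg meets at most $m$ clean
groups, and no vertex is on more than three legs. The legs still avoid $U$,
because $U$ is a union of groups. This proves~\eqref{eq:claim}.

Starting from $U=\emptyset$, apply~\eqref{eq:claim} for as long as possible,
each time adding to $U$ all groups met by the new unit. No group is then met by
two units. At the end,
\[
 \delta n/2\le\vol(U')\le C^{mM+2}|U|\le C^{mM+2}M(1+m^2)\sum_B|V(B)|,
\]
where the sum is over the blocks of the units. By (a), the loops have total
length $\Omega(n)$. We finish by finding one cycle that contains all of them.

\bigskip

\emph{Joining the loops.}
If there is only one unit, close its loop by a path in its switch. Otherwise,
form $J$ from $H$ by deleting the blocks of all units and adding, for each
unit, a terminal adjacent to the second vertices of its legs. Assign to each
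edge at a terminal the port at which one such leg starts. Different edges at a
terminal receive different ports. The set $T$ of terminals is independent, and
$J$ contains $N^*$ and all legs, apart from their first vertices.

Let $S\subseteq V(J)\setminus T$, and put $r=\omega_T(J-S)$. Suppose that $S$
meets $s_i$ cells of color $i$, and the $i$th legs of $\ell_i$ units. Then
\[
 \sum_is_i\le|S|\qquad\text{and}\qquad\sum_i\ell_i\le3|S|.
\]
Legs of different units end in different cells. So all but at most
$s_i+\ell_i$ terminals are joined in $J-S$ to a cell of color $i$ that avoids
$S$. Consequently, at least $r-s_i-\ell_i$ components of $N^*-S$ contain a cell
of color $i$, and~\eqref{eq:color} gives
\[
 r-1\le3|S|/m+109s_i+\ell_i.
\]
Averaging over $i$ yields $r-1\le115|S|/m\le|S|/648$. By
Corollary~\ref{cor:euler}, some internally disjoint $T$-paths represent a
connected multigraph on $T$ with all degrees even. Add to this multigraph one
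loop edge at each terminal, standing for the loop of its unit. Its edges now
correspond to pairwise disjoint paths in $H$, which end at ports and are
otherwise disjoint from all switches.

An Euler tour of the multigraph pairs up the ports in use at each switch. The
tour can be chosen so that no two pairs cross. This is a known observation
(see~\cite{AK}), and we recall the proof. Place the ports of each switch in
their cyclic order on a circle, draw the pairs as chords, and choose the tour
with least total chord length. If two chords cross, reverse the part of the
tour between the two corresponding visits. This replaces the diagonals of a
convex quadrilateral by two opposite sides, which reduces the total length.

Finally, join the pairs at each switch by disjoint paths inside that switch.
This turns the Euler tour into a cycle of $H$ containing every loop. Hence
$\circum(G)\ge\circum(H)=\Omega(n)=\Omega(|\cT|)$.
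\end{proof}

\bigskip

\begin{proof}[Proof of Corollary~\ref{cor:tough}]
By Theorem~\ref{thm:FR}, $G$ has a spanning tree of maximum degree at most
$2/t+3$. Lemma~\ref{lem:partition} divides it into connected sets of sizes
between $\lambda$ and $6\lambda/t$. They form a $t_0$-tough family with at
least $tn/(6\lambda)\ge3$ members, so Theorem~\ref{thm:main} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:MZ}]
Suppose $G$ satisfies~\eqref{eq:MZ}, and $r\ge2$ components of $G-S$ have at
least $\lambda$ vertices. Then $K|S|\ge(r-1)h(\lambda)\ge rh(\lambda)/2$.
Taking $\lambda=1$ shows that $G$ is $t$-tough for $t=\min\{1,h(1)/(2K)\}$. If
$h$ is unbounded, choose $\lambda$ with $h(\lambda)\ge2Kt_0$ and apply
Corollary~\ref{cor:tough}.

If $h$ is bounded, let $G$ be a balanced binary tree of order $n-1$ together
with a vertex adjacent to all of it, as in~\cite{SV1}. This graph is
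$2$-connected and has circumference $O(\log n)$. Since
$\omega(G-S)-1\le2|S|$ for all $S$, it satisfies~\eqref{eq:MZ} with
$K=2\sup h$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:degree}]
Partition $V(G)$ into connected sets of sizes between $\lambda$ and
$(\Delta+1)\lambda$. If $r\ge2$ components of $G-S$ contain one of these sets,
then each sends at least $t_0\Delta$ edges to $S$, so $|S|\ge t_0r$. The
partition is therefore a $t_0$-tough family with at least
$n/((\Delta+1)\lambda)\ge3$ members, and Theorem~\ref{thm:main} applies.
\end{proof}

\end{document}
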